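# Orthant walks with an infinite group are not D-finite

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every three-dimensional small-step octant model with an infinite group has a non-D-finite generating function. This confirms a conjecture of Bostan, Bousquet-Mélou, Kauers and Melczer, and answers a question of Kauers and Wang. We prove the same in every dimension for step sets not contained in a half-space. In fact, the generating function satisfies no linear differential equation in the length variable. The proof applies the obstinate kernel method to the survival probability of an exponentially tilted walk.

## 1. Introduction

A *model* is a set of steps $\mathcal S\subset\{-1,0,1\}^d$, with $d\ge2$, together with weights $w_s>0$. It is *unweighted* if all weights equal 1. Write
$$S(x)=\sum_{s\in\mathcal S}w_sx^s=A_ix_i+B_i+C_i/x_i,$$
where $A_i,B_i,C_i$ do not involve $x_i$. The *group* $G$ of the model is generated by the birational involutions $\sigma_1,\dots,\sigma_d$, where $\sigma_i$ replaces $x_i$ by $C_i/(A_ix_i)$. It preserves $S$.

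We translate the orthant to $\mathcal O=\{1,2,\dots\}^d$, fix a starting point $a\in\mathcal O$, and put
$$Q(x;t)=\sum_\gamma w(\gamma)\,x^{\mathrm{end}(\gamma)}\,t^{|\gamma|}.$$
The sum is over walks from $a$ that stay in $\mathcal O$, and $w(\gamma)$ is the product of the step weights. We always assume:

**(A)** Such walks reach points whose coordinates are all arbitrarily large.

We say that $Q$ is *D-finite in $t$* if it satisfies a nontrivial linear differential equation in $t$ with coefficients in $\mathbb C(x,t)$. Every D-finite series has this property.

### Previous results

For the 79 unweighted quadrant models, $Q$ is D-finite if and only if $G$ is finite [4, 5, 7, 17, 18, 19]. Dreyfus, Elvey Price and Raschel [8] proved this for weighted quadrant models, in each variable separately.

Bostan, Bousquet-Mélou, Kauers and Melczer [3] asked whether this persists in the octant. They studied the models with at most six steps, and conjectured non-D-finiteness for those with an infinite group. Du, Hou and Wang [9] proved that these groups are indeed infinite, and obtained non-D-finiteness for some of the models. Bogosel, Perrollaz, Raschel and Trotignon [2] obtained it for families with a product (Hadamard) structure. Their approach needs an irrational critical exponent. In dimension three this exponent comes from an eigenvalue of a spherical triangle, whose arithmetic nature is generally unknown.

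The census in [1, 15] contains 10,908,263 three-dimensional models. Kauers and Wang [15] showed that 10,905,833 of them have an infinite group, and asked whether any of those is D-finite. Recent work in arbitrary dimension [11, 14] relates $G$ to a linear reflection group, but does not determine the nature of $Q$.

### The new result

We use three definitions.

- A model is *nonsingular* if $\mathcal S$ lies in no closed half-space whose boundary contains $0$.
- An octant model is *three-dimensional* [3] if, on the cone generated by $\mathcal S$, none of the three inequalities $\xi_i\ge0$ follows from the other two.
- A *square edge* is an edge $[s^-,s^+]$ of the convex hull of $\mathcal S$ whose midpoint $s^0$ is a step, with $w_{s^0}^2=4w_{s^-}w_{s^+}$. Unweighted models have no square edge.

**Theorem.** *Assume (A) and one of the following.*

*(a) The model is an unweighted three-dimensional octant model, singular or not.*

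*(b) The model is nonsingular, and either $d\le3$ or there is no square edge.*

*If $G$ is infinite, then $Q$ is not D-finite in $t$. In particular, $Q$ is not D-finite.*

The models of the census have no unused steps, so they satisfy (A) by concatenation of walks. Part (a) therefore settles all 10,905,833 infinite-group models. Part (b) covers nonsingular unweighted models in every dimension, and arbitrary weights in dimension three.

The theorem concerns the complete generating function. We make no claim about special values such as $Q(1,\dots,1;t)$. Nor do we address the converse implication, which is suspected to fail for $d=3$ [1, 3].

### Method

In *Three osculating walkers* [6], Bousquet-Mélou writes a step-by-step functional equation and cancels its kernel. She then eliminates the unknown boundary series by repeatedly applying the involutions that preserve the kernel. This *obstinate kernel method* has its roots in [12].

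We perform the same elimination at positive real points. There it says that a survival probability continues analytically by odd reflection in the $\sigma_i$ (Section 2). This gives one continuation for each element of $G$. If $Q$ is D-finite in $t$, all these continuations solve a single differential system of finite rank. We show that this forces $G$ to be finite.

## 2. The kernel method and the survival probability

Let $\mathcal S^\vee=\{n\in\mathbb R^d:n\cdot s\ge0\text{ for all }s\in\mathcal S\}$. In both cases of the theorem,
$$\text{every nonzero } n\in\mathcal S^\vee \text{ has at least two positive coordinates.}\tag{1}$$
In case (b), $\mathcal S^\vee=\{0\}$. In case (a), having no positive coordinate contradicts (A), and having exactly one makes an inequality redundant. It follows in both cases that $\mathcal S$ spans $\mathbb R^d$ and that $A_i,C_i\neq0$.

Put $x=e^u$. Each $\sigma_i$ becomes an analytic diffeomorphism of $\mathbb R^d$ with Jacobian $-1$. Define
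$$h_i=\partial S/\partial u_i=A_ix_i-C_i/x_i,\qquad M_i=\{h_i=0\},$$
$$\Delta=\{h_j>0\text{ for all }j\},\qquad \Delta_i=\{h_i=0,\ h_j>0\text{ for }j\ne i\}.$$
Then $h_i\circ\sigma_i=-h_i$, and the *mirror* $M_i$ is the fixed set of $\sigma_i$.

The Hessian of $S$ in $u$ is positive definite. The gradient $\nabla S$ is an analytic diffeomorphism onto the interior of the cone generated by $\mathcal S$. Hence $\Delta$ is connected. Each facet $\Delta_i$ is nonempty, since otherwise a separating hyperplane would contradict (1).

An *exit path* is a walk from $a$ whose last point is its first point outside $\mathcal O$. Its *type* is the least $j$ such that the $j$-th coordinate of that point is zero. Let $F_j(x;t)$ be the generating function of exit paths of type $j$. It does not involve $x_j$. Adding one step at a time gives
$$(1-tS(x))\,Q(x;t)=x^a-\sum_jF_j(x;t).\tag{2}$$

Let $\mathbb P_u$ be the law of the random walk from $a$ with step probabilities $w_se^{s\cdot u}/S(u)$. Its drift is $\nabla S(u)/S(u)$. We cancel the kernel by putting
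$$R_j(u)=F_j(e^u;1/S(u))=e^{a\cdot u}\,\mathbb P_u(\text{the walk exits with type }j).$$
The right side of (2) becomes
$$f(u)=e^{a\cdot u}-\sum_jR_j(u)=e^{a\cdot u}\,\mathbb P_u(\text{the walk never exits}).$$

Let $u$ be complex, and let $u'$ be real and agree with $\operatorname{Re}u$ outside coordinate $j$. Comparing terms shows that
$$S(u')\le|S(u)|\quad\Longrightarrow\quad R_j(u)\text{ converges absolutely, and }|R_j(u)|\le e^{a\cdot u'}.\tag{3}$$
Where $h_j>0$, decreasing $u_j$ decreases $S$. So at such a point $R_j$ is analytic, and $F_j$ converges in a neighbourhood of $(e^u,1/S(u))$.

**Lemma 1.** *The function $f$ is continuous on $\mathbb R^d$, zero outside $\Delta$, and positive and analytic on $\Delta$. The function*
$$f_i=f-f\circ\sigma_i$$
*is analytic near $\Delta_i$. It equals $f$ where $h_i\ge0$, and $-f\circ\sigma_i$ where $h_i\le0$.*

*Proof.* Outside $\Delta$, some coordinate has nonpositive drift and hits zero almost surely. Inside $\Delta$, let $\mu=\min_ih_i/S$. By the gambler's ruin formula, a coordinate started at height $L$ hits zero with probability at most $(1-\mu)^L$. With (A), this gives $f>0$.

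The function $f$ is a decreasing limit of continuous functions, so it is upper semicontinuous. Being nonnegative, it is continuous at its zeros. It is analytic on $\Delta$ by (3).

Put $\Phi_i=e^{a\cdot u}-\sum_{j\ne i}R_j$. This is analytic near $\Delta_i$. Since $R_i\circ\sigma_i=R_i$, the series $R_i$ cancels in $f_i$:
$$f_i=\Phi_i-\Phi_i\circ\sigma_i.\tag{4}$$
This proves analyticity. The last assertion holds because $f$ vanishes outside $\Delta$. ∎

**From now on, assume that $Q$ is D-finite in $t$.** We must prove that $G$ is finite.

**Lemma 2.** *For each $i$ there is a nonzero operator $L_i\in\mathbb C[x][\partial/\partial x_i]$ that annihilates $f\circ g$ on $g^{-1}\Delta$, for every $g\in G$.*

*Proof.* By (2), $\sum_jF_j$ is D-finite in $t$. Setting $x_i=0$ preserves this property: first divide the equation by the largest possible power of $x_i$. Since $F_i=(\sum_{j\ge i}F_j)|_{x_i=0}$, induction shows that each $F_i$ is D-finite in $t$, with an equation not involving $x_i$.

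Substituting $t=1/S(x)$ shows that $R_i$ satisfies, on $\Delta$, a linear differential equation in $x_i$ over $\mathbb C(x)$. On $\Delta$ we have $f\circ\sigma_i=0$, that is, $R_i=\Phi_i\circ\sigma_i$. So $\Phi_i\circ\sigma_i$ satisfies this equation on a full neighbourhood of a point of $\Delta_i$.

Since $\sigma_i$ is a rational substitution in $x_i$, the function $\Phi_i$ also satisfies such an equation. By (4), so does $f_i$. Hence there is a nonzero $L_i$ with $L_if=0$ on the connected set $\Delta$.

Now suppose that $L_i$ annihilates $f\circ g$ on $g^{-1}\Delta$. The function $f_j\circ g$ is analytic across $g^{-1}\Delta_j$. It equals $f\circ g$ on one side and $-f\circ\sigma_jg$ on the other. Thus $L_i$ annihilates $f\circ\sigma_jg$ on $(\sigma_jg)^{-1}\Delta$. Induction on the length of $g$ finishes the proof. ∎

Call an analytic function a *solution* if every $L_i$ annihilates it. Let $p$ be the product of the leading coefficients of the $L_i$, and $\rho$ the product of their orders.

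For a solution $\psi$, consider the $\rho$ derivatives $\partial^\alpha\psi$ with $\alpha_i<\operatorname{ord}L_i$ for all $i$. They satisfy a first-order linear system in each variable, with coefficients in $\mathbb C[x,1/p]$. This gives two standard facts.

- **(S1)** The solutions on a connected open set form a space of dimension at most $\rho$.
- **(S2)** A germ of a solution continues analytically along every path in $(\mathbb C^*)^d$ that avoids $\{p=0\}$.

## 3. Pairs of generators

**Proposition 3.** *For $i\ne j$, the projection of $\mathcal S$ on coordinates $i,j$ is nonsingular, and $\sigma_i\sigma_j$ has finite order.*

*Proof.* Take $(i,j)=(1,2)$. Let $\mathcal B$ be the connected open set of $b=(u_3,\dots,u_d,E)$ with $E>\inf_{u_1,u_2}S$. For $b\in\mathcal B$, let $\Gamma_b$ be the strictly convex curve $S=E$ in the $(u_1,u_2)$-plane.

The vector field $h_2\partial_{u_1}-h_1\partial_{u_2}$ is tangent to $\Gamma_b$ and does not vanish there. Both $\sigma_1$ and $\sigma_2$ reverse it, because they preserve $S$ and reverse $du_1\wedge du_2$. We parametrize $\Gamma_b$ by a positive multiple $\varphi$ of the time along this field. There are two cases.

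*Closed case: the projection is nonsingular.* Then $\Gamma_b$ is a closed curve. Normalize $\varphi$ to have period $\varpi=2\pi$.

*Open case: the projection is singular.* Then $d=3$, and by (1) some $n\in\mathcal S^\vee$ has $n_1,n_2>0=n_3$. With $r=x_2/x_1$, we therefore have
$$S=\alpha/r+\beta r+\gamma+\delta_1x_1+\delta_2x_1r+\delta_3x_1^2r.$$
The coefficients are nonnegative functions of $x_3$. Moreover $\alpha,\beta>0$, and the $\delta_k$ are not all zero.

Let $r_-<r_+$ be the roots of $\alpha/r+\beta r+\gamma=E$. The curve $\Gamma_b$ is parametrized by $r\in(r_-,r_+)$. At its two ends, $x_1\to0$ and $h_2\to\pm\beta(r_+-r_-)$.

Let $\varphi$ be $\beta(r_+-r_-)$ times the time. It ranges over $\mathbb R$. At the end $r\to r_+$, the difference $\varphi-\log x_1$ is holomorphic in $(b,x_1)$ at $x_1=0$. Consequently, locally in $b$, the point $x$ extends holomorphically to a half-plane $\operatorname{Re}\varphi\ll0$. There it has period $\varpi=2\pi\mathrm i$ in $\varphi$.

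In both cases the normal $(h_1,h_2)$ turns monotonically along $\Gamma_b$ and sweeps the first quadrant. Choose the origin of $\varphi$ so that the arc $\{h_1,h_2\ge0\}$ is $0\le\varphi\le\theta(b)$. The function $\theta$ is analytic on $\mathcal B$, and
$$\sigma_1:\varphi\mapsto-\varphi,\qquad\sigma_2:\varphi\mapsto2\theta(b)-\varphi.$$
Write $U(b,\varphi)\in\mathbb R^d$ for the parametrization. It is an analytic local diffeomorphism.

**Step 1. There is a nonempty connected open set $\mathcal B'\subset\mathcal B$ over which $h_k>0$ on this arc, for all $k\ge3$.**

If the model is nonsingular, take small curves around a point where $h_1=h_2=0$ and all other $h_k$ are positive.

Otherwise $d=3$. Fix $u^0$ and $E>S(u^0)$. Call $u$ *bad* if
$$S(u)=E,\qquad u_3\ge u_3^0,\qquad h_1,h_2\ge0\ge h_3.$$
Convexity gives $\nabla S(u)\cdot(u-u^0)>0$. So a bad point has $u_1>u_1^0$ or $u_2>u_2^0$. An unbounded sequence of bad points would then have a limiting direction $-n$, where $n\in\mathcal S^\vee$ has two nonpositive coordinates. By (1), the bad points form a compact set.

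Neither $u^0$ nor any bad point maximizes $u_3$ on $\{S\le E\}$. So some $(c,E)\in\mathcal B$ has $c$ larger than the third coordinates of all these points. A small neighbourhood of $(c,E)$ is the required set.

**Step 2. The function $\theta$ is constant.**

Extend $f\circ U$ from $0\le\varphi\le\theta(b)$ to a function $\tilde f$ on $\mathcal B'\times\mathbb R$ that is odd and $2\theta(b)$-periodic in $\varphi$. By Lemma 1, $\tilde f$ is analytic. By the identity theorem, it is everywhere locally the pullback of a solution.

In the open case, write $p=x_1^k(p_k(b)+O(x_1))$ at the end $r_+$. Shrink $\mathcal B'$ around a point where $p_k\neq0$. Then (S2) extends $\tilde f$ holomorphically to $\operatorname{Re}\varphi\ll0$.

In both cases the translates $\tilde f(b,\varphi+n\varpi)$ are pullbacks of solutions by the same map. By (S1), there are constants $c_n$, not all zero and independent of $b$, such that
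$$\sum_{n=0}^{\rho}c_n\,\tilde f(b,\varphi+n\varpi)=0.$$

The Fourier coefficient of $e^{\mathrm i\pi\varphi/\theta(b)}$ in $\tilde f$ is nonzero, because $\tilde f$ is odd and is positive on $(0,\theta(b))$. Translation by $\varpi$ multiplies this coefficient by
$$\lambda(b)=e^{\mathrm i\pi\varpi/\theta(b)}.\tag{5}$$
Hence $\sum_nc_n\lambda(b)^n=0$. By continuity, $\lambda$ and $\theta$ are constant on $\mathcal B'$. By analyticity, $\theta$ is constant on $\mathcal B$.

**Step 3. Conclusion.**

In the open case, $\sigma_1\sigma_2$ multiplies $x_1$ by $r_-/r_++o(1)$ at the end $r_+$. So $e^{2\theta}=r_+/r_-$, which increases strictly with $E$. This case is therefore impossible.

In the closed case, $\sigma_2\sigma_1$ is a rotation of $\Gamma_b$ with rotation number $\theta/\pi$. Fix $u_3,\dots,u_d$ and let $E\to\infty$. We show that the limiting rotation number is rational. (The possible limits are listed in [11].)

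For $k=1,2$ we have $\sigma_k=\tau_k+O(1)$ on the plane, where the tropicalization $\tau_k$ is a positively homogeneous, piecewise linear involution. It preserves $\mathbb Z^2$ and the proper function $\max_s(s_1u_1+s_2u_2)$. So every lattice point is periodic under $\tau_2\tau_1$. The induced homeomorphism of the circle of directions thus has a rational rotation number.

Under radial projection, $\sigma_2\sigma_1|_{\Gamma_b}$ converges uniformly to that homeomorphism. Rotation numbers are continuous, so the constant $\theta/\pi$ is rational. Hence $\sigma_2\sigma_1$ has finite order. ∎

## 4. Singular octant models

We use two published classifications of quadrant models having steps of both signs in each coordinate. Stationary steps do not affect the group and are ignored.

First, consider an unweighted model contained in the hexagon $\{\pm(1,0),\pm(0,1),\pm(1,-1)\}$. If it is nonsingular, its group is finite exactly when it is a triangle, two opposite pairs, or the whole hexagon [7]. Triangles and the hexagon give order 6, and $\{\pm(1,0),\pm(1,-1)\}$ gives order 8. The models $\{\pm(1,-1),(1,1)\}$ and $\{\pm(1,0),\pm(0,1),(1,1)\}$ have infinite groups [7].

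Second, Kauers and Yatchak [16] show the following for weights $a_{k,l}$, up to symmetries of the square.

- If the group has order 6, then either there is a square edge, or
$$a_{1,1}=a_{-1,-1}=0,\qquad a_{1,0}a_{-1,0}=a_{0,1}a_{0,-1}=a_{1,-1}a_{-1,1}.\tag{6}$$
- If the group has order 8, then the steps are $\pm(1,0),\pm(1,-1)$, and
$$a_{1,0}a_{-1,0}=a_{1,-1}a_{-1,1}.\tag{7}$$

**Proposition 4.** *No singular unweighted three-dimensional octant model satisfying (A) has the properties stated in Proposition 3.*

*Proof.* Suppose that one does. Since the projections are nonsingular, the connected set $\mathcal S^\vee\setminus\{0\}$ avoids the coordinate planes. Changing signs of coordinates conjugates $G$, so we may assume that this set lies in $(0,\infty)^3$.

Let $n$ span an extreme ray of $\mathcal S^\vee$, and order the coordinates so that $1=n_1\le n_2\le n_3$. Some step has $s_2+s_3<0$, which forces $n_2=1$. The set $\mathcal S_0=\mathcal S\cap n^\perp$ spans $n^\perp$, so $n_3\in\{1,2\}$. If possible, choose the ray so that $n_3=2$.

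Replace $x_k$ by $\varepsilon^{n_k}x_k$ and let $\varepsilon\to0$. Only the steps of $\mathcal S_0$ survive. A relation $(\sigma_i\sigma_j)^m=1$ passes to the $(i,j)$-projection of $\mathcal S_0$ whenever the group of that projection is defined.

If that projection is nonsingular, the order of $\sigma_i\sigma_j$ is unchanged in the limit. Indeed, an analytic map of finite order has the same order as its linear part at a fixed point. Here the linear part at the minimum of $S$ in $(u_i,u_j)$ varies continuously with $\varepsilon$.

If $n_3=1$, then $\mathcal S^\vee$ is a single ray, so $\mathcal S_0$ positively spans $n^\perp$. By [7], it is a triangle, two opposite pairs, or the whole hexagon $\{e_i-e_j\}$.

We apply (6) and (7) to pairs of variables, giving the third variable a positive transcendental value $z$. Square edges cannot occur, because each weight is a Laurent polynomial in $z$ with leading coefficient 1. Since $\mathcal S$ spans $\mathbb R^3$, it contains an *extra* step $s$, with $n\cdot s>0$.

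*Case 1: $n_3=1$, and $\mathcal S_0$ is a triangle or the hexagon.* All three pairs satisfy (6). So no step has two coordinates equal to 1, and every extra step is a unit vector. Say $e_1\in\mathcal S$. After exchanging coordinates 2 and 3 if necessary, $e_3-e_1\in\mathcal S$. For the pair $(1,2)$, we get $a_{1,0}a_{-1,0}\in\{z,z+1\}$, whereas $a_{1,-1}a_{-1,1}\in\{0,1\}$. This contradicts (6).

*Case 2: $n_3=1$ and, after permuting coordinates, $\mathcal S_0=\{\pm(1,-1,0),\pm(1,0,-1)\}$.* The pairs $(1,2)$ and $(1,3)$ have groups of order 8. So the only possible extra steps are $(1,0,0)$ and $(-1,1,1)$, and (7) forces both to occur. At $x_1=1$, the pair $(2,3)$ then gives the model $\{\pm(1,0),\pm(0,1),(1,1)\}$, whose group is infinite.

*Case 3: $n_3=2$.* There are steps with $s_2+s_3<0$, with $s_1+s_3<0$, and with $s_3<0$. They must be $(1,-1,0)$, $(-1,1,0)$ and $(1,1,-1)$. The step $(-1,-1,1)$ also occurs, since otherwise the $(1,2)$-projection of $\mathcal S_0$ has an infinite group.

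The pairs $(1,3)$ and $(2,3)$ therefore have groups of order 8, and every extra step has $s_3=0$. By symmetry, assume that one has $s_1\ne0$. For the pair $(1,3)$, we get $a_{1,0}a_{-1,0}>1=a_{1,-1}a_{-1,1}$. This contradicts (7). ∎

Thus the singular models in (a) are never D-finite in $t$. The other models in (a) fall under (b). **For the rest of the paper the model is nonsingular.**

## 5. The linear part of $G$ is finite

Rescale the variables so that $S$ has its minimum at $u=0$. This preserves hypothesis (b) and D-finiteness in $t$. The group $G$ fixes $0$.

Give $\mathbb R^d$ the inner product $\langle\cdot,\cdot\rangle$ defined by the Hessian of $S$ at $0$. The derivative of $\sigma_i$ at $0$ is then the orthogonal reflection along $e_i$. As in [14], let $H$ be the group generated by these reflections. Let $G_0$ be the kernel of the derivative map $G\to H$.

Define $\theta_{ij}\in(0,\pi)$ by
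$$\cos\theta_{ij}=-\frac{\langle e_i,e_j\rangle}{|e_i|\,|e_j|}.$$
This is the constant $\theta$ of Section 3. Indeed, as $\Gamma_b$ shrinks to $0$, its rescaled parametrization tends to uniform circular motion for this inner product.

**Lemma 5.** *If $\pi/\theta_{ij}$ is not an integer, then $p$ vanishes on $g(M_i\cap M_j)$ for every $g\in G$.*

*Proof.* Take $(i,j)=(1,2)$. Let $u^0\in M_1\cap M_2$ satisfy $h_k(u^0)>0$ for $k\ge3$. Suppose that $p$ does not vanish on a ball $\Omega$ around $g(u^0)$.

In Section 3, choose $\mathcal B'$ to consist of curves around $u^0$ so small that $g(\Gamma_b)\subset\Omega$. By Lemma 2 and (S2), the solution $f\circ g^{-1}$ on the image of $\{0<\varphi<\theta\}$ extends to a solution $\psi$ on $\Omega$.

Then $\tilde f=\psi\circ g\circ U$, so $\tilde f$ is $2\pi$-periodic. This gives $\lambda=1$ in (5), that is, $\pi/\theta_{12}\in\mathbb Z$, a contradiction.

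So $p(g(u^0))=0$. The points $u^0$ form a nonempty open subset of the connected analytic manifold $M_1\cap M_2$, and the lemma follows. ∎

Let $p_0$ be the lowest nonzero homogeneous part of $p(e^u)$ at $u=0$.

**Proposition 6.** *The group $H$ is finite.*

*Proof.* Join $i$ and $j$ when $\theta_{ij}\neq\pi/2$. Then $H$ is the product of groups $H_I$, one for each connected component $I$ of this graph. They act irreducibly on the mutually orthogonal spaces $V_I=\operatorname{span}(e_i:i\in I)$.

If $|I|\le2$, then $H_I$ is finite by Proposition 3. If all $\pi/\theta_{ij}$ with distinct $i,j\in I$ are integers, then $H_I$ is a quotient of a Coxeter group with positive definite Gram matrix. It is therefore finite.

In the remaining case, $|I|\ge3$ and Lemma 5 applies to some $i,j\in I$. Passing to tangent spaces shows that $p_0$ vanishes on every $H$-translate of $\{e_i,e_j\}^\perp$.

By a theorem of Eaton and Perlman [10], an infinite irreducible group generated by orthogonal reflections is dense in the orthogonal group. The space $\{e_i,e_j\}^\perp$ contains $V_I^\perp$ and a nonzero vector of $V_I$. So if $H_I$ were infinite, the union of the translates would be dense in $\mathbb R^d$. This contradicts $p_0\ne0$. ∎

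It remains to show that $G_0$ is trivial.

## 6. Elements of $G_0$ preserve the mirrors

We need two estimates. In the first, the walk is pushed into the cone using the invariance principle, as in [13].

**Lemma 7.** *There are $c,K>0$ such that $f(u)\ge c\,(\min_ih_i(u))^K$ for all $u\in\Delta$ near $0$.*

*Proof.* Call the least coordinate of a point its *depth*. The steps are bounded, and their covariance under $\mathbb P_u$ is continuous and positive definite. So Donsker's theorem applies uniformly for $u$ near $0$.

It gives $L_0$ and $c_0>0$ such that, for $L\ge L_0$, the following has probability at least $c_0$: every coordinate of the centred displacement stays above $-L/2$ for $L^2$ steps, and ends above $L$. The drift has nonnegative coordinates. Hence from depth at least $L$, the walk reaches depth at least $2L$ before exiting with probability at least $c_0$.

By (A), it reaches depth $L_0$ with probability bounded below. Let $\mu=\min_ih_i/S$. After $O(\log(1/\mu))$ doublings, the depth exceeds $\mu^{-1}\log(2d)$. From there the walk survives with probability at least $1/2$, by the estimate in the proof of Lemma 1. ∎

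**Lemma 8.** *Let $\Omega\subset\mathbb R^d$ be bounded, open and convex. Let $\psi$ be analytic on $\Omega$. Suppose that, for some $g\in G$, we have $\psi=f\circ g$ on a nonempty open subset of $g^{-1}\Delta$. Then*
$$|\psi|\le\max\{f(u):S(u)\le\sup\nolimits_\Omega S\}\quad\text{on }\Omega.$$

*Proof.* Call a connected component $\Omega'$ of $\{\psi\neq0\}$ *good* if, for some $g'\in G$, we have $g'\Omega'\subset\Delta$ and $\psi=\pm f\circ g'$ on $\Omega'$. The bound holds on good components, because $G$ preserves $S$.

A component is good as soon as this identity holds on a nonempty open subset of $\Omega'\cap g'^{-1}\Delta$. Indeed, the identity then holds on a connected component of that intersection. This component has no boundary point in $\Omega'$, since $f$ vanishes continuously on $\partial\Delta$. In particular, a good component exists.

Let $Z$ be the union of all sets $g'^{-1}(M_i\cap M_j)$ with $g'\in G$ and $i\ne j$. It is a countable union of submanifolds of codimension 2. Fix $u^0\notin Z$ in a good component. For almost every $u\in\Omega$, the segment $[u^0,u]$ avoids $Z$. The function $\psi$ has finitely many zeros on this segment.

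Suppose that the segment reaches a zero $z$ from a good component, with group element $g'$. Then $g'(z)$ lies in some facet $\Delta_i$. By Lemma 1 and the identity theorem, $\psi=\pm f_i\circ g'$ near $z$. So the next component met by the segment is good, with group element $g'$ or $\sigma_ig'$.

The bound therefore holds at almost every $u$, and everywhere by continuity. ∎

**Proposition 9.** *Every $g\in G_0$ preserves every mirror $M_i$.*

*Proof.* Fix a vector $\xi$ with $\xi_i=0$ and $\xi_j>0$ for $j\neq i$. The analytic curve
$$u(r)=(\nabla S)^{-1}(r\xi)=rz_0+O(r^2)$$
lies in $M_i$, and $\langle e_j,z_0\rangle=\xi_j$ for all $j$. Consider the complex cones
$$\mathcal C(\delta,\eta)=\{rz:0<r<\eta,\ z\in\mathbb C^d,\ |z-z_0|<\delta\}.$$
Let $\mathcal A_k$ be the space of functions that are holomorphic and $O(|u|^k)$ on some such cone. Two functions are identified if they agree on a smaller cone.

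**Step 1. We have $f_i\in\mathcal A_0$.**

For $j\ne i$, choose $\varepsilon>0$ with $|z_0-\varepsilon e_j|<|z_0|$. For $u=rz$, put $u'=\operatorname{Re}u-\varepsilon re_j$. Since
$$S(u)=S(0)+\tfrac12\langle u,u\rangle+O(|u|^3),$$
we have $S(u')<|S(u)|$ on a small enough cone. By (3), $R_j\in\mathcal A_0$, and so $\Phi_i\in\mathcal A_0$. The derivative of $\sigma_i$ at $0$ fixes $z_0$, so $\Phi_i\circ\sigma_i\in\mathcal A_0$ too. Now apply (4).

Put $T\psi=\psi\circ g$. Since $g(u)=u+O(|u|^2)$, the operator $T$ acts on each $\mathcal A_k$. Cauchy's estimates give
$$(T-1)\mathcal A_k\subset\mathcal A_{k+1}.\tag{8}$$

**Step 2. The sequence $(T^nf_i)_{n\ge0}$ is bounded in a finite-dimensional space.**

Suppose that $f_i$ is defined on $\mathcal C(\delta,\eta)$. Then $T^nf_i$ is defined on $\mathcal C(\delta/2,\eta_n)$ for some $\eta_n>0$.

Choose a real open ball $D\subset\{|z-z_0|<\delta/2\}$ on whose closure $p_0\neq0$ and $\langle e_j,\cdot\rangle>0$ for all $j$. For small $\eta'$, the convex open set
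$$\Omega=\{rz:0<r<\eta',\ z\in D\}$$
avoids $\{p=0\}$.

Points of $\Omega$ close enough to $0$ lie in $g^{-n}\Delta$, and there $T^nf_i=f\circ g^n$. By Lemma 2 and (S2), this function extends to a solution $\psi_n$ on $\Omega$. The $\psi_n$ lie in a finite-dimensional space by (S1), and are uniformly bounded by Lemma 8. By the identity theorem, they satisfy exactly the same linear relations as the $T^nf_i$. This proves the claim.

**Step 3. The difference $f_i\circ g-f_i$ vanishes to infinite order.**

The powers of $T$ are bounded on the span of the $T^nf_i$. So 1 is at most a simple root of the minimal polynomial of $T$ on this space. Hence there is a polynomial $q$ with $q(1)=1$ that annihilates $\chi=(T-1)f_i$.

Write $q(X)=1-(X-1)q_1(X)$. Then $\chi=(T-1)q_1(T)\chi$. By (8) and induction, $\chi\in\mathcal A_k$ for every $k$.

**Step 4. Conclusion.**

Since $f_i$ vanishes on $M_i$, Step 3 gives $f_i(g(u(r)))=O(r^k)$ for every $k$. For $j\ne i$, the function $h_j$ is at least a constant times $r$, both at $g(u(r))$ and at its image under $\sigma_i$. So Lemmas 1 and 7 give, for some $c'>0$,
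$$|f_i(g(u(r)))|\ge c'\min\bigl(r,\ |h_i(g(u(r)))|\bigr)^K.$$
Thus $h_i(g(u(r)))=O(r^k)$ for every $k$. This function is analytic at $r=0$, so it vanishes identically.

The curves $u(r)$ cover $\Delta_i$. Hence $h_i\circ g=0$ on $\Delta_i$, and then on $M_i$ by analyticity. The same argument applies to $g^{-1}$. ∎

## 7. The group $G_0$ is trivial

A nontrivial analytic germ tangent to the identity has infinite order. So it suffices to show that each $g\in G_0$ has finite order.

A *divisorial valuation* of $\mathbb C(x)$ is the order of vanishing along a prime divisor on a smooth variety birational to $(\mathbb C^*)^d$. The group $G$ permutes these valuations. It preserves $S$, and it preserves up to sign the form
$$\omega=d\log x_1\wedge\dots\wedge d\log x_d.$$
The next lemma is standard in toric geometry. We include its proof.

**Lemma 10.** *Let $v$ be a divisorial valuation. Suppose that $d\log z_1\wedge\dots\wedge d\log z_d$ has a pole at $v$, where $z_k\in\mathbb C(x)^*$. Then $v(z)\neq0$, and $v$ is monomial in $z$:*
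$$v\Bigl(\sum_\alpha c_\alpha z^\alpha\Bigr)=\min_{c_\alpha\ne0}\alpha\cdot v(z).$$

*Proof.* If $v(z)=0$, the form is regular. So after an invertible monomial change we may assume $v(z)=(m,0,\dots,0)$ with $m>0$. The pole is then simple. Its residue is $m\,d\log\bar z_2\wedge\dots\wedge d\log\bar z_d$, where bars denote restriction to the divisor.

This residue is nonzero, so $\bar z_2,\dots,\bar z_d$ are algebraically independent. Hence every nonzero Laurent polynomial in $z_2,\dots,z_d$ has valuation zero. Distinct powers of $z_1$ have distinct valuations, and the formula follows. ∎

In particular, a pole $v$ of $\omega$ is determined by the vector $\nu=v(x)\in\mathbb Z^d\setminus\{0\}$. By nonsingularity,
$$v(S)=\min_{s\in\mathcal S}\nu\cdot s<0,\tag{9}$$
and only finitely many $\nu$ give any one value of $v(S)$. Therefore *every pole of $\omega$ has a finite $G$-orbit*.

### 7.1. Models without a square edge

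Fix $i$, and let $x'$ denote the variables other than $x_i$. If $A_i/C_i$ is not a square in $\mathbb C(x')$, put $y_i=A_ix_i^2/C_i$. Otherwise put $y_i=x_i\sqrt{A_i/C_i}$, taking the root that is positive at positive points.

In either case, $y_i-1$ is an irreducible polynomial in $\mathbb C(x')[x_i]$ that vanishes on $M_i$. Let $P_i$ be the corresponding irreducible Laurent polynomial, and let $v_i$ be its valuation. By Proposition 9, $G_0$ fixes $v_i$.

**Lemma 11.** *Suppose that there is no square edge. Let $v$ be a divisorial valuation at which $\omega$ has order zero. If $v(S)\ge0$ and $v(y_i-1)>0$, then $v=v_i$.*

*Proof.* The form $d\log(y_i-1)\wedge\bigwedge_{k\ne i}d\log x_k$ is a nonzero constant multiple of $y_i\omega/(y_i-1)$. It has a pole at $v$. By Lemma 10, $v$ is monomial on $\mathbb C(x')$.

If $v(x')=0$, then $v$ is trivial on $\mathbb C(x')$. It is then the valuation of the irreducible polynomial $y_i-1$, as required.

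Otherwise put $\nu=v(x)\ne0$ and $m=\min_s\nu\cdot s<0$. The valuation of each of $A_ix_i$, $B_i$, $C_i/x_i$ is the least $\nu$-weight of its monomials. Since $v(S)>m$, at least two of these three valuations equal $m$. Since $v(y_i-1)>0$, it follows that
$$v(A_ix_i)=v(C_i/x_i)=m<v(A_ix_i-C_i/x_i).$$

Let $\alpha x_i+\beta+\gamma/x_i$ be the part of $S$ of weight $m$. Then $\alpha\gamma\ne0$. Both this part and $\alpha x_i-\gamma/x_i$ have valuation greater than $m$. So
$$\beta^2-4\alpha\gamma=(\alpha x_i-\gamma/x_i)^2+(\beta+\alpha x_i+\gamma/x_i)(\beta-\alpha x_i-\gamma/x_i)$$
has valuation greater than $2m$. But it is a Laurent polynomial in $x'$ whose monomials all have weight $2m$. Hence $\beta^2=4\alpha\gamma$.

Let $s^+,s^0,s^-$ be the leading exponents of $\alpha x_i,\beta,\gamma/x_i$ for a generic linear form $\ell$. Comparing leading terms gives
$$s^++s^-=2s^0,\qquad w_{s^0}^2=4w_{s^+}w_{s^-}.$$
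Adjust $\ell(e_i)$ so that $\ell(s^+)=\ell(s^-)$. These three steps are then exactly the steps that maximize $\ell$ on the face $\nu\cdot s=m$. They form a square edge, a contradiction. ∎

Let $g\in G_0$. Replacing $g$ by a power, we may assume that it fixes the $2d$ poles of $\omega$ given by $x_k=0$ and $x_k=\infty$. Put $\zeta=1/(y_i-1)$.

Suppose that $\zeta\circ g^n$ has a pole along a prime divisor $D$ of the torus. The valuation $\psi\mapsto\operatorname{ord}_D(\psi\circ g^n)$ satisfies the hypotheses of Lemma 11, so it equals $v_i$. Since $g$ fixes $v_i$, we have $D=\{P_i=0\}$, and the pole is simple.

Thus $P_i\cdot(\zeta\circ g^n)$ is a Laurent polynomial. Its orders at $x_k=0$ and $x_k=\infty$ do not depend on $n$. So the functions $\zeta\circ g^n$ span a finite-dimensional space $W$.

Again put $T\psi=\psi\circ g$. Define the order of a rational function at $u=0$ as the order of its numerator minus that of its denominator. Since $g$ is tangent to the identity, $T-1$ strictly increases this order. The order takes finitely many values on $W\setminus\{0\}$, so $T-1$ is nilpotent on $W$. Hence $\zeta(g^n(u))$ is a polynomial in $n$, for almost every $u\in\mathbb R^d$.

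The map $g$ preserves Lebesgue measure and the compact sets $\{S\le E\}$. By Poincaré's recurrence theorem, for almost every $u$ this polynomial is bounded along a subsequence. It is therefore constant.

So $y_i\circ g=y_i$ for every $i$. The differential of $\log y_i$ at $0$ is a positive multiple of $\langle e_i,\cdot\rangle$. Thus the $y_i$ are local coordinates at $0$, and $g$ is the identity.

### 7.2. Arbitrary weights when $d\le3$

For $d=2$, Proposition 3 already shows that $G$ is finite. Let $d=3$ and $g\in G_0$. We use standard facts about algebraic surfaces [20].

Choose a smooth projective compactification of the torus on which $S$ is a morphism to $\mathbb P^1$. For all but finitely many real $E>S(0)$, the fibre over $E$ is smooth. Let $X$ be its component containing the real sphere $\Sigma_E=\{u\in\mathbb R^3:S(u)=E\}$.

By (9), the poles of $\omega$ lie over $\infty$. So $\omega/dS$ is a holomorphic 2-form on $X$, with no zero in the torus. Moreover, $X$ is birational to a hypersurface in $(\mathbb P^1)^3$ of degree at most 2 in each variable. By adjunction, its Kodaira dimension is at most 0.

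The minimal model $X_0$ of $X$ therefore has trivial canonical bundle. The map $X\to X_0$ contracts only zeros of the 2-form, so it is an isomorphism near $\Sigma_E$. The birational self-map of $X_0$ induced by $g$ is an automorphism.

Let $Z_i\subset X_0$ be the Zariski closure of the circle $M_i\cap\Sigma_E$. These are three distinct irreducible curves, and $g$ preserves each by Proposition 9. Adjunction gives $Z_i^2\ge-2$. Any two of the circles meet at the two points of $\Sigma_E$ where the remaining coordinate is extremal. So $Z_i\cdot Z_j\ge2$, and
$$(Z_1+Z_2+Z_3)^2\ge-6+12>0.$$

A multiple of this effective divisor maps $X_0$ birationally onto a projective surface, on which $g$ acts by a projective transformation. The projective transformations preserving that surface form a linear algebraic group. This group is finite, because $X_0$ is not covered by rational curves.

So $g$ has finite order on $\Sigma_E$. Some fixed power of $g$ is therefore the identity on uncountably many of these spheres. Their union is Zariski dense, so $g$ has finite order.

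### End of the proof

Under hypothesis (b), if $Q$ is D-finite in $t$, then $H$ is finite by Proposition 6, and $G_0$ is trivial by Sections 7.1 and 7.2. Hence $G$ is finite. Under hypothesis (a), the nonsingular models are covered by (b), and the singular ones by Propositions 3 and 4. This proves the Theorem. ∎
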